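\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lma}{Lemma}[section]
\newtheorem{Dfi}{Definition}
\newtheorem{Rm}{Remark}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bp}{\vec{\Phi}}
\newcommand{\bH}{\vec{H}}
\newcommand{\bV}{\vec{V}}
\newcommand{\bo}{\vec{\omega}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Gonality and the Conformal Willmore Problem}
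\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract :} We study the least Willmore energy of a conformal immersion into $\R^m$ of a given compact Riemann surface of genus $\g$. We show that conformal immersions whose domains degenerate to a metric graph have, in the limit, energy at least $4\pi$ times the gonality of that graph. It follows that, in every genus and codimension, the supremum over the moduli space of the least energy of a branched conformal immersion is exactly $4\pi\lfloor(\g+3)/2\rfloor$. In codimension at least two, the same holds for smooth immersions. A typical surface is four times cheaper. For a Weil--Petersson random surface of large genus, and in a large but fixed codimension, the least energy is $\pi\g/2$ up to an arbitrarily small relative error.

\section{Introduction}

\subsection{The Willmore Functional and the Conformal Willmore Equation}

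Let $X$ be a compact connected Riemann surface of genus $\g\ge1$, and let $m\ge3$. An immersion $\bp:X\to\R^m$ is conformal if, in every holomorphic coordinate $z=x_1+ix_2$,
\be\label{conf}
\partial_{x_i}\bp\cdot\partial_{x_j}\bp\;=\;e^{2\lambda}\,\delta_{ij}\:.
\ee
Its area form, mean curvature vector and Willmore energy are
\be\label{wil}
d\mu=e^{2\lambda}dx_1dx_2\:,\qquad \bH=\tfrac12\,e^{-2\lambda}\Delta\bp\:,\qquad W(\bp)=\int_X|\bH|^2\,d\mu\:.
\ee
The critical points of $W$ under infinitesimal conformal variations solve the {\it conformal Willmore equation}. This is the Willmore equation with a holomorphic quadratic differential as a Lagrange multiplier \cite{BPP}. Bernard and Rivi\`ere \cite{BR} showed that the limits of local Palais--Smale sequences of $W$ satisfy this equation.

The analysis of \cite{BR} takes place on a fixed conformal disk. On a closed surface, two global questions arise. How much energy is needed to realize a given conformal structure? And how much must a sequence spend for its conformal structure to degenerate in a given way? The second question concerns a loss of compactness which local arguments cannot detect. In this paper we give a lower bound for every type of degeneration, and we determine the largest and the typical answers to the first question.

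\subsection{Weak Conformal Immersions and the Constrained Minimum}

We work in the function space used in \cite{BR}, and we allow branch points.

\begin{Dfi}
The class $\cF(X,\R^m)$ consists of the maps $\bp\in(W^{2,2}\cap W^{1,\infty})(X,\R^m)$ which satisfy (\ref{conf}) with $e^{2\lambda}>0$ almost everywhere, and for which the energy (\ref{wil}) is finite. We set
\[
\cW_m(X):=\inf\big\{W(\bp)\;;\;\bp\in\cF(X,\R^m)\big\}\:,
\]
and we let $\cW^*_m(X)\ge\cW_m(X)$ be the infimum of $W$ over smooth conformal immersions.
\end{Dfi}

Smooth conformal immersions always exist, by the work of Garsia \cite{Ga} and R\"uedy \cite{Ru}. Kuwert and Sch\"atzle \cite{KS} proved that $\cW_m^*(X)$ is attained if it is smaller than $8\pi$ and $m\in\{3,4\}$. Kuwert and Li \cite{KL}, and independently Rivi\`ere \cite{Riv1}, obtained a minimizer for every $X$ among branched conformal immersions with square-integrable second fundamental form. That class lies in $\cF(X,\R^m)$ and contains all the competitors which we shall construct. Every statement below about $\cW_m$ therefore holds for their minimum too.

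Most of what is known about the values of these infima concerns tori. Explicit minimizers are given in \cite{LY}, \cite{MR}, \cite{NS} and \cite{HN}, and the conjectural picture is described in \cite{HP}. The least value over all tori is $2\pi^2$, by Marques and Neves \cite{MN} for $m=3$ and by the recent preprint of Ni and Wang \cite{NW} for all $m$. In the other direction, Lamm and Sch\"atzle \cite{LS} proved that $\cW_4^*\le8\pi$ for every torus.

In higher genus, the general lower bound is the inequality of Li and Yau \cite{LY},
\be\label{liyau}
W(\bp)\;\ge\;\tfrac12\,\lambda_1(X,g)\,\mathrm{Area}(X,g)\:,
\ee
where $g$ is any conformal metric on $X$ and $\lambda_1$ is the first positive eigenvalue of its Laplacian. For degenerating conformal structures, Kuwert and Li \cite{KL} and Rivi\`ere \cite{Riv2} found the threshold, at most $8\pi$, below which no degeneration occurs. The sequences which degenerate with energy $8\pi$ are analyzed by Scharrer, Schlierf and West \cite{SSW}.

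\section{Main Results}

\subsection{Degenerating Sequences}

Let $G$ be a finite connected graph, with loops and multiple edges allowed. Giving each edge $e$ a length $\ell_e>0$ produces a {\it metric graph} $\Gamma$.

\begin{Dfi}\label{degen}
A sequence $(X_k)$ of compact Riemann surfaces degenerates to $\Gamma$ if $X_k$ is a union of pieces $P_v^k$, one for each vertex, and of cylinders $Z_e^k$, one for each edge, glued along their boundary circles in the pattern of $G$, in such a way that:
\begin{itemize}
\item[i)] $Z_e^k$ is biholomorphic to $[0,L_e^k]\times S^1$, where $L_e^k/L_k\to\ell_e$ for some sequence $L_k\to\infty$\,;
\item[ii)] $P_v^k$ is the image of a fixed compact connected bordered Riemann surface $P_v$ under a $K$-quasiconformal diffeomorphism, with $K$ independent of $k$. The pull-back to $\partial P_v$ of the angular measure of the cylinders is also independent of $k$.
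\end{itemize}
We denote by $\pi_k:X_k\to\Gamma$ the map which collapses $P_v^k$ to $v$ and sends $(t,\theta)\in Z_e^k$ to the point of $e$ with coordinate $t\ell_e/L_e^k$.
\end{Dfi}

This describes convergence to a nodal curve with dual graph $G$, when the pinched annuli have comparable moduli.

We recall some vocabulary from the theory of divisors on graphs \cite{Ba}. A {\it rational function} on $\Gamma$ is a continuous function $\phi$ which is affine with integer slope on each of finitely many segments covering $\Gamma$. The sum of its outgoing slopes at a point $p$ is denoted $\ord_p\phi$. An {\it effective divisor} is a finitely supported function $D:\Gamma\to\Z_{\ge0}$, and its degree is $\sum_pD(p)$. It has {\it positive rank} if, for every $\xi\in\Gamma$, some rational function $\phi$ satisfies
\be\label{rank}
D(p)+\ord_p\phi\;\ge\;0\quad\text{for all }p\in\Gamma\:,\qquad D(\xi)+\ord_\xi\phi\;\ge\;1\:.
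\ee
The {\it gonality} $\gon(\Gamma)$ is the least degree of an effective divisor of positive rank.

\begin{Th}\label{th-spec}
Let $(X_k)$ degenerate to $\Gamma$, and let $\bp_k\in\cF(X_k,\R^m)$. Then
\[
\liminf_{k\to\infty}W(\bp_k)\;\ge\;4\pi\,\gon(\Gamma)\:.
\]
More precisely, if the energies are bounded and the measures $\frac1{4\pi}(\pi_k)_*\big(|\bH_k|^2d\mu_k\big)$ converge weakly to a measure $\mathfrak{m}$ on $\Gamma$, then $D(p):=\lfloor\mathfrak{m}(\{p\})\rfloor$ is a divisor of positive rank.
\end{Th}

No equation is imposed on $\bp_k$. The theorem thus applies to Palais--Smale sequences and to minimizing sequences alike. A graph containing a cycle has gonality at least two, which gives the familiar value $8\pi$. Other graphs give arbitrarily high thresholds.

If $\bp_k$ is a branched cover of degree $d$ of a round sphere, then $W(\bp_k)=4\pi d$. For such maps, Theorem~\ref{th-spec} is an analytic form of Baker's specialization lemma \cite{Ba}, on which it is modeled. A general immersion defines no meromorphic function. In its place we use the functions $\log|\bp_k-y|$, and we prove that their slopes along the necks become integers in the limit.

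\subsection{The Largest Value of the Constrained Minimum}

Let $\mathcal{M}_\g$ be the moduli space of compact Riemann surfaces of genus $\g$.

\begin{Th}\label{th-sup}
For every $\g\ge1$ and every $m\ge3$,
\[
\sup_{X\in\mathcal{M}_\g}\cW_m(X)\;=\;4\pi\Big\lfloor\frac{\g+3}{2}\Big\rfloor\:.
\]
For $m\ge4$, the same identity holds with $\cW_m^*$ in place of $\cW_m$.
\end{Th}

The integer $\lfloor(\g+3)/2\rfloor$ is the least degree of a nonconstant meromorphic function on a general curve of genus $\g$. The upper bound for $\cW_m$ is therefore classical. The content of the theorem is that there are conformal classes in which no immersion, in the given $\R^m$, does appreciably better than a branched cover of the sphere. These classes are explicit: they are the ones which degenerate to a generic chain of $\g$ loops. The case $\g=1$ follows from \cite{KL} and \cite{LS}. For $\g\ge3$, the value exceeds $8\pi$ and is, to our knowledge, new.

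\subsection{Typical Conformal Classes}

The classes which realize Theorem~\ref{th-sup} are exceptional. We equip $\mathcal{M}_\g$ with the Weil--Petersson probability measure.

\begin{Th}\label{th-rand}
For every $\eps>0$ there exists $m_0$ such that, for each $m\ge m_0$, the inequalities
\[
\Big(\frac\pi2-\eps\Big)\,\g\;\le\;\cW_m(X)\;\le\;\cW^*_m(X)\;\le\;\Big(\frac\pi2+\eps\Big)\,\g
\]
hold on a subset of $\mathcal{M}_\g$ whose probability tends to $1$ as $\g\to\infty$.
\end{Th}

The dimension $m_0$ does not depend on the genus. The lower bound combines (\ref{liyau}) with the spectral gap of random surfaces \cite{AM}, \cite{HMT}. Our contribution is the upper bound, which shows that the Li--Yau inequality is asymptotically sharp for most conformal classes.

The construction uses three known devices: maps built from the translates of a radial function, as in Besson, Courtois and Gallot \cite{BCG}; the twists of Nash \cite{Na}; and Garsia's fixed point argument \cite{Ga}. The constant $\pi/2$ corresponds to a metric of curvature $-8$. That metric also appears in Song's work \cite{So} on harmonic maps and minimal surfaces in spheres of large dimension.

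Our last statement shows that (\ref{liyau}) can account for only a quarter of the value in Theorem~\ref{th-sup}.

\begin{Prop}\label{pr-eig}
Let $\Lambda(\g)$ be the supremum of $\lambda_1\cdot\mathrm{Area}$ over all smooth metrics on the closed oriented surface of genus $\g$. Then $\Lambda(\g)/\g\to\pi$ as $\g\to\infty$.
\end{Prop}

We do not know a reference for this limit. The upper bounds for $\limsup\Lambda(\g)/\g$ known to us are $4\pi$, from the Yang--Yau inequality \cite{YY}, and $3.056\,\pi$, due to Karpukhin and Vinokurov \cite{KV}.

\begin{Rm}
Two questions remain open. For smooth immersions into $\R^3$, we obtain only the lower bound in Theorem~\ref{th-sup}. For a given $m$, such as $m=3$, we do not determine the typical value of $\cW_m(X)/\g$; we only know that it lies asymptotically between $\pi/2$ and $2\pi$.
\end{Rm}

\section{Proofs of the Theorems}

\subsection{Proof of Theorem~\ref{th-spec}}

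\subsubsection{Logarithmic Potentials}

Let $\bp\in\cF(X,\R^m)$. Differentiating (\ref{conf}) shows that $\bH$ is normal almost everywhere. We view $\R^m$ as a hyperplane of $\R^{m+1}$. For $y=(y_0,\delta)$ with $y_0\in\R^m$ and $\delta>0$, we set
\[
\bV:=\bp-y\:,\qquad u:=\log|\bV|\;\in\;(W^{2,2}\cap W^{1,\infty})(X)\:.
\]
Let $\bV^\top$ and $\bV^\perp$ be the tangential and normal parts of $\bV$ in $\R^{m+1}$. We introduce the nonnegative measures
\[
\sigma_y\::=\:2\,\bigg|\frac{\bH}{2}+\frac{\bV^\perp}{|\bV|^2}\bigg|^2d\mu\:,\qquad\nu\::=\:\frac12\,|\bH|^2\,d\mu\:.
\]
The following lemma is a form of Simon's monotonicity formula \cite{Sim}. What matters for us is that $\nu$ does not depend on $y$.

\begin{Lma}\label{pot}
We have $\Delta u=\sigma_y-\nu$, and both measures have total mass $W(\bp)/2$. Moreover,
\be\label{two}
\sigma_y\;\ge\;\frac{2\,\delta^2}{|\bV|^4}\,d\mu\:,\qquad\frac{|\bV^\perp|^2}{|\bV|^4}\,d\mu\;\le\;\sigma_y+\nu\:.
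\ee
Finally, for almost every $p\in X$ and every neighborhood $U$ of $p$,
\be\label{atom}
\liminf_{\delta\to0}\;\sigma_{(\bp(p),\delta)}(U)\;\ge\;2\pi\:.
\ee
\end{Lma}
\pf In a holomorphic coordinate, (\ref{conf}) gives
\[
e^{-2\lambda}\Delta u\;=\;\frac{2+2\,\bV\cdot\bH}{|\bV|^2}-\frac{2\,|\bV^\top|^2}{|\bV|^4}\;=\;\frac{2\,\bV^\perp\cdot\bH}{|\bV|^2}+\frac{2\,|\bV^\perp|^2}{|\bV|^4}\:.
\]
Completing the square yields $\Delta u=\sigma_y-\nu$. The two masses agree because $X$ is closed. The last coordinate of $\bV^\perp$ is $-\delta$ and that of $\bH$ is zero, whence the first inequality in (\ref{two}). The second follows from $|a-b|^2\le2|a|^2+2|b|^2$.

Let $p$ be a Lebesgue point of $e^{2\lambda}$ at which $\bp$ is differentiable, with $d\bp(p)$ conformal and nonzero. In the first inequality of (\ref{two}) we substitute $z=p+\delta w$, restrict to a bounded disk in $w$, and let $\delta\to0$. Exhausting the plane, we bound the left-hand side of (\ref{atom}) from below by
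\[
\int_{\C}\frac{2\,e^{2\lambda(p)}}{\big(1+e^{2\lambda(p)}|w|^2\big)^2}\,dw\;=\;2\pi\:.
\]
\qed

\subsubsection{Integer Slopes}

On a cylinder, $\bar u(t)$ denotes the mean of $u(t,\cdot)$. The next lemma is the main step of the proof.

\begin{Lma}\label{int}
Let $\bp_k\in\cF(X_k,\R^m)$ have bounded energy, and let $u_k$, $\sigma_k$, $\nu_k$ be associated with $\bp_k$ and with points $y_k$ as above. Suppose that $X_k$ contains a conformal cylinder $Q_k=[-T_k,T_k]\times S^1$ such that
\[
T_k\to\infty\:,\qquad(\sigma_k+\nu_k)(Q_k)\to0\:,\qquad\bar u_k'(0)\to s\:.
\]
Then $s$ is an integer.
\end{Lma}
\pf We pass to subsequences freely. All convergences are local on $\R\times S^1$.

{\it Step 1.} Since $\Delta u_k\to0$ in $L^1$, the functions $\bar u_k-\bar u_k(0)$ converge to $st$. By Lemma~\ref{L1}, the integral of $|\nabla u_k|$ over $[t,t+1]\times S^1$ is bounded independently of $k$ and $t$. Hence $u_k-\bar u_k(0)$ converges in $L^1$ to a harmonic function with bounded gradient. By Liouville's theorem this function is affine, so it equals $st$. Thus
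\[
v_k:=u_k-\bar u_k(0)-st\;\longrightarrow\;0\quad\text{in $L^1$ and a.e.}\:,\qquad\Delta v_k\longrightarrow0\quad\text{in }L^1\:.
\]
Let $T(r)=\max\{-1,\min\{r,1\}\}$ and $J(r)=\int_0^rT$, so that $0\le J(r)\le|r|$. For every test function $\psi$,
\[
\int\psi\,\big|\nabla T(v_k)\big|^2\;=\;-\int\psi\,T(v_k)\,\Delta v_k+\int J(v_k)\,\Delta\psi\;\longrightarrow\;0\:.
\]
With $E_k:=\{|v_k|<1\}$, this reads
\be\label{trunc}
\mathbf{1}_{E_k}\nabla v_k\;\longrightarrow\;0\qquad\text{in }L^2\:.
\ee

{\it Step 2.} Write $\bV_k=e^{u_k}\bo_k$ with $|\bo_k|=1$, and put $\rho_k=e^{\lambda_k-u_k}$. Conformality gives
\[
|\nabla\bo_k|^2=2\rho_k^2-|\nabla u_k|^2\:,\qquad\rho_k^2-|\nabla u_k|^2=e^{2\lambda_k}\frac{|\bV_k^\perp|^2}{|\bV_k|^4}\:.
\]
The last expression tends to zero in $L^1$, by (\ref{two}). Together with (\ref{trunc}), this shows that $\mathbf{1}_{E_k}\rho_k$ and $\mathbf{1}_{E_k}\nabla\bo_k$ are bounded in $L^2$.

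Fix $\eta\in C_c^\infty(-1,1)$ with $\eta(0)=1$. The maps $\eta(v_k)\bo_k$ are bounded in $W^{1,2}$. They converge to some $\bo$, weakly in $W^{1,2}$ and strongly in $L^2$. Since $\eta(v_k)\to1$ almost everywhere, $|\bo|=1$. By (\ref{trunc}), we also have $\eta(v_k)\nabla\bo_k\rightharpoonup\nabla\bo$ in $L^2$.

{\it Step 3.} The equation $\Delta\bV_k=2e^{2\lambda_k}\bH_k$ is equivalent to
\[
\Delta\bo_k+2\,\nabla u_k\cdot\nabla\bo_k+\big(\Delta u_k+|\nabla u_k|^2\big)\,\bo_k\;=\;2\,\rho_k\,e^{\lambda_k}\bH_k\:.
\]
We multiply it by $\psi\,\eta(v_k)$, integrate, and integrate the first term by parts. We also write $\nabla u_k=(s,0)+\nabla v_k$. Every term which contains $\nabla v_k$ tends to zero, by (\ref{trunc}) and Step 2. So does the term containing $\Delta u_k$. So does the right-hand side, because $e^{\lambda_k}\bH_k\to0$ in $L^2$. In the limit,
\[
\Delta\bo+2s\,\partial_t\bo+s^2\bo\;=\;0\:,\qquad\text{that is,}\qquad\Delta\big(e^{st}\bo\big)=0\quad\text{on }\R\times S^1\:.
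\]
Some Fourier coefficient $a_j(t)$ of $e^{st}\bo(t,\cdot)$ is not identically zero. It solves $a_j''=j^2a_j$, and it satisfies $|a_j(t)|\le e^{st}$ for all $t\in\R$. Letting $t\to\pm\infty$ forces $s=\pm j$.
\qed

\subsubsection{Passing to the Limit}

Since $\deg D\le\mathfrak{m}(\Gamma)=\lim W(\bp_k)/4\pi$, it suffices to prove the second assertion of the theorem. In the notation of Lemma~\ref{pot}, its hypothesis is that $(\pi_k)_*\nu_k\rightharpoonup2\pi\,\mathfrak{m}$.

Fix $\xi\in\Gamma$. By (\ref{atom}), we can choose points $y_k$ and open sets $U_k\subset X_k$ such that $\pi_k(U_k)$ shrinks to $\xi$, and such that $\sigma_k:=\sigma_{y_k}$ satisfies $\sigma_k(U_k)\ge2\pi-1/k$. Along a subsequence,
\be\label{massxi}
(\pi_k)_*\sigma_k\;\rightharpoonup\;2\pi\,\mathfrak{n}\:,\qquad\mathfrak{n}\ge0\:,\qquad\mathfrak{n}(\{\xi\})\ge1\:.
\ee
Let $u_k=\log|\bp_k-y_k|$, and let $c_k$ be its mean on one chosen boundary circle of the decomposition. For $\tau\in[0,\ell_e]$ we define, using the means on $Z_e^k$,
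\[
\phi_{k,e}(\tau):=\frac{\bar u_k(\tau L_e^k/\ell_e)-c_k}{L_k}\:,\qquad s_{k,e}(\tau):=\bar u_k'(\tau L_e^k/\ell_e)\:.
\]
Since $\int|\Delta u_k|\le W(\bp_k)$, the functions $s_{k,e}$ have uniformly bounded variation. Lemma~\ref{L1}, applied to cylinders of length one, then shows that they are uniformly bounded. Applied to $P_v$, together with the trace inequality, the same lemma shows that the means of $u_k$ on the boundary circles of $P_v^k$ differ by $O(1)$.

We now use Helly's theorem and the connectedness of $G$. Along a further subsequence, $s_{k,e}\to s_e$ pointwise, with $s_e$ of bounded variation. The functions $\phi_{k,e}$ converge uniformly, and their limits form a {\it continuous} function $\phi$ on $\Gamma$ with $\phi'=s_e$ almost everywhere on $e$.

Let $\tau$ be an interior point of $e$ which is not an atom of $\mathfrak{m}+\mathfrak{n}$. Let $Q_k\subset Z_e^k$ be the cylinder of half-length $\sqrt{L_k}$ centered on $\pi_k^{-1}(\tau)$. Then $\pi_k(Q_k)$ shrinks to $\tau$, so $(\sigma_k+\nu_k)(Q_k)\to0$. Lemma~\ref{int} gives $s_e(\tau)\in\Z$. Thus $s_e$ has bounded variation and takes integer values outside a countable set. It agrees almost everywhere with a step function having finitely many steps, and so $\phi$ is a rational function.

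Let $\chi$ be continuous on $\Gamma$ and smooth on each edge. Then
\[
\int_{X_k}(\chi\circ\pi_k)\,\Delta u_k\;=\;-\,2\pi\sum_e\int_0^{\ell_e}\chi'\,s_{k,e}\,d\tau\:,
\]
and in the limit $\int\chi\,d(\mathfrak{n}-\mathfrak{m})=-\int_\Gamma\chi'\phi'$. Concentrating $\chi$ at a point $p$, we obtain
\[
\mathfrak{m}(\{p\})+\ord_p\phi\;=\;\mathfrak{n}(\{p\})\:.
\]
Since $\ord_p\phi$ is an integer, we may take integer parts:
\[
D(p)+\ord_p\phi\;=\;\big\lfloor\mathfrak{n}(\{p\})\big\rfloor\:.
\]
By (\ref{massxi}), this is (\ref{rank}). The divisor $D$ does not depend on $\xi$, so it has positive rank.
\qed

\subsection{Proof of Theorem~\ref{th-sup}}

\subsubsection{The Lower Bound}

A {\it chain of $\g$ loops} has vertices $v_0,\dots,v_\g$, and two edges of lengths $\ell_i$ and $\ell_i'$ between $v_{i-1}$ and $v_i$. It is called generic if no ratio $\ell_i/\ell_i'$ is a quotient of two positive integers whose sum is at most $2\g-2$. Irrational ratios are an example.

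We use the theorem of Cools, Draisma, Payne and Robeva \cite[Theorem 1.1]{CDPR}. For $\g\ge2$, a generic chain $\Gamma$ carries no effective divisor of degree $d$ and rank at least $r$ when $\g-(r+1)(\g-d+r)<0$. With $r=1$, this gives
\[
\gon(\Gamma)\;\ge\;\Big\lceil\frac{\g+2}{2}\Big\rceil\;=\;\Big\lfloor\frac{\g+3}{2}\Big\rfloor\:.
\]
For $\g=1$ the chain is a circle, whose gonality is $2$, and the same bound holds.

For each vertex, let $P_v$ be a sphere with one round disk removed for each incident edge. Join these pieces by flat cylinders of lengths $k\ell_e$. The resulting surfaces $X_k$ have genus $\g$ and degenerate to $\Gamma$. Applying Theorem~\ref{th-spec} to almost minimizers, we find
\[
\liminf_{k\to\infty}\cW_m(X_k)\;\ge\;4\pi\Big\lfloor\frac{\g+3}{2}\Big\rfloor\:.
\]

\subsubsection{The Upper Bound}

Every $X\in\mathcal{M}_\g$ carries a nonconstant meromorphic function of degree $d\le\lfloor(\g+3)/2\rfloor$, see \cite{KlL}. Viewed as a map onto the unit sphere of $\R^3$, it belongs to $\cF(X,\R^m)$ and has energy $4\pi d$. This proves the first identity of the theorem. The second follows from the next lemma, which was obtained for double covers by tori in \cite{LS}.

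\begin{Lma}
If $X$ carries a nonconstant meromorphic function $f$ of degree $d$, then $\cW_4^*(X)\le4\pi d$.
\end{Lma}
\pf After composing with a M\"obius transformation, $f$ has $d$ simple poles. Let $h_0:X\to\C$ be smooth, supported in small disks around the critical points of $f$, and equal to a holomorphic coordinate near each of them. Let $U$ be a disk, away from the poles and from the support of $h_0$, on which $z=f$ is a coordinate. We use the map $\Pi$ and its differential $P$ from (T1) in the Appendix.

We first choose real functions $h_1,\dots,h_N\in C_c^\infty(U)$ with disjoint supports. We require that the vectors $P\kappa_j$, where $\kappa_j:=(\partial_{\bar z}h_j)^2$, generate the whole space $H^0(K_X^2)^*$ as a convex cone.

To do so, fix a real $\zeta\in C_c^\infty(\C)$ with $\int(\partial_{\bar z}\zeta)^2\ne0$, and consider $h(z)=\zeta\big(e^{-i\alpha}(z-p)/r\big)$. As $r\to0$, the functional $P\big((\partial_{\bar z}h)^2\big)$ tends to a fixed nonzero multiple of $q\mapsto e^{2i\alpha}q(p)$. These limits generate the whole space as a cone, because no nonzero $q$ vanishes on $U$. Finitely many of them suffice, and the property is stable under perturbation. We may therefore take the points $p$ distinct and $r$ small.

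For $s\in(0,\infty)^N$ and $\eps>0$, we set
\[
h:=h_0+\sum_j\sqrt{s_j}\,h_j\:,\qquad\vec\Psi_{\eps,s}:=(f,\eps h)\;:\;X\setminus f^{-1}(\infty)\longrightarrow\C^2=\R^4\:.
\]
This is an immersion. It is holomorphic outside a fixed compact set which contains neither poles nor critical points of $f$. By (\ref{belt}), its Beltrami coefficient is
\[
\kappa_{\eps,s}\;=\;\eps^2\Big(\kappa_0+\sum_js_j\kappa_j\Big)+O(\eps^4)\:,\qquad\kappa_0:=\frac{\overline{\partial_zh_0}\;\partial_{\bar z}h_0}{|f'|^2}\:,
\]
in $L^\infty$, uniformly for bounded $s$.

Hence $\eps^{-2}\Pi(\kappa_{\eps,s})$ converges locally uniformly to the affine map $s\mapsto P\kappa_0+\sum s_jP\kappa_j$. By the choice of the $h_j$, this affine map is onto and vanishes at a point of $(0,\infty)^N$. For small $\eps$, Brouwer's theorem provides $s=s(\eps)$, bounded as $\eps\to0$, with $\Pi(\kappa_{\eps,s})=0$.

On the compact set above, $\vec\Psi_{\eps,s}$ converges smoothly to $(f,0)$. Elsewhere it is minimal. Thus $\int|\bH|^2d\mu\to0$. Near the poles, its image lies in the plane $\C\times\{0\}$. Inverting about a point off the image therefore gives a smooth immersion of the closed surface, and the induced conformal structure is isomorphic to that of $X$.

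It remains to compute the energy. Let $K$ be the Gaussian curvature. The form $(|\bH|^2-K)\,d\mu$ is invariant under inversion, while $\int K\,d\mu$ changes from $2\pi\chi(X)-4\pi d$ to $2\pi\chi(X)$. The energy of the inverted surface is thus $4\pi d+o(1)$.
\qed

\subsection{Proof of Theorem~\ref{th-rand}}

In this section $\g\ge2$, and $g_0$ is the hyperbolic metric of $X$. The $g_0$-area of a set $E$ is denoted $|E|$, so that $|X|=4\pi(\g-1)$. The injectivity radius $\inj(x)$ is a $1$-Lipschitz function of $x$. We use three facts about Weil--Petersson random surfaces as $\g\to\infty$.
\begin{itemize}
\item[(R1)] For small $\delta>0$, the probability that $\min\inj<\delta$ is at most $C\delta^2$, with $C$ independent of $\g$ \cite[Theorem 4.2]{Mir}.
\item[(R2)] For every $R$, the ratio $|\{\inj\le R\}|/\g$ tends to $0$ in probability \cite{Mir}, \cite{Mo}.
\item[(R3)] For every $\eps>0$, the probability that $\lambda_1(X,g_0)\ge\frac14-\eps$ tends to $1$ \cite{AM}, \cite{HMT}.
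\end{itemize}

\subsubsection{The Lower Bound}

We check that (\ref{liyau}) holds in the class $\cF(X,\R^m)$. In the notation of Lemma~\ref{pot}, the map
\[
\vec\Psi\::=\:|\bV|^{-2}\Big(2\delta\,(\bp-y_0)\,,\;|\bp-y_0|^2-\delta^2\Big)
\]
is conformal with values in $S^m$. By (\ref{two}), its area is $\int4\delta^2|\bV|^{-4}d\mu\le W(\bp)$.

The level sets of $\bp$ are negligible, because $d\bp\ne0$ almost everywhere. Hersch's balancing lemma (see \cite{LY}) thus provides $y$ such that $\vec\Psi$ has zero mean with respect to $g_0$. It follows that
\[
\lambda_1(X,g_0)\,|X|\;\le\;\int_X|\nabla\vec\Psi|^2\;\le\;2\,W(\bp)\:.
\]
With (R3), this gives the lower bound, for every $m$.

\subsubsection{The Upper Bound}

In view of (R1) and (R2), the upper bound follows from the next lemma, upon letting first $\g\to\infty$ and then $\delta\to0$.

\begin{Lma}\label{constr}
For every $\eps\in(0,1)$ there exist $m$ and $R_1$ with the following property. For every $\delta>0$ there is a constant $C(\eps,\delta)$ such that each closed hyperbolic surface with $\inj\ge\delta$ satisfies
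\[
\cW_m^*(X)\;\le\;\Big(\frac18+\eps\Big)|X|\;+\;C(\eps,\delta)\,\big|\{\inj\le R_1\}\big|\:.
\]
\end{Lma}
\pf We shall choose successively a function $b$, a small number $t\le1/60$, and a small number $\eta<1$. None of them depends on $\delta$ or on $X$. Constants denoted $C$ are universal, and those denoted $C_b$ depend on $b$ only.

\medskip
{\it Step 1: a radial function.} On the hyperbolic plane, with radial coordinate $r$, consider $b=e^{-r/2}\zeta(r/S)$ for a fixed nonzero $\zeta\in C_c^\infty(1,2)$. We have $\Delta b=b''+(\coth r)\,b'$, and the area element is $\sinh r\,dr\,d\theta$. A direct computation gives
\be\label{quarter}
\frac{\int|\nabla b|^2}{\int b^2}\longrightarrow\frac14\qquad\text{and}\qquad\frac{\int|\Delta b|^2}{\int|\nabla b|^2}\longrightarrow\frac14\qquad\text{as }S\to\infty\:.
\ee
We fix $S$ large and multiply $b$ by a constant, so that
\[
\int|\nabla b|^2=2\:,\qquad\int|\Delta b|^2\le\frac12+\eps\:.
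\]
Let $R\ge1$ be such that $b$ is supported in the open disk of radius $R$. We put $R_1:=2R+4$.

\medskip
{\it Step 2: the main component.} Let $\{x_i\}$ be a maximal $\eta$-separated subset of $X$, and let $\alpha_i$ be the area of the Voronoi cell of $x_i$. Keeping only the indices with $\inj(x_i)>R$, we define
\[
\bp_1(x)\::=\:\Big(\sqrt{\alpha_i}\;b\big(\mathrm{dist}(x,x_i)\big)\Big)_i\:,\qquad G_1:=d\bp_1\cdot d\bp_1\:.
\]
The cells which contribute at $x$ lie in the ball of radius $R+1$ about $x$. Hence the derivatives of $\bp_1$ up to order three are bounded by $C_b$ on all of $X$.

Where $\inj>2R+2$, the quantities $G_1$ and $|\Delta\bp_1|^2$ are Riemann sums for integrals over the hyperbolic plane. The first integral is rotation invariant and has trace $2$, so it equals $g_0$. Therefore
\be\label{riem}
|G_1-g_0|\le C_b\,\eta\:,\qquad|\Delta\bp_1|^2\le\tfrac12+\eps+C_b\,\eta\qquad\text{on }\{\inj>2R+2\}\:.
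\ee

\medskip
{\it Step 3: a family of defects.} Let $r(x)=\frac1{10}\min\{1,\inj(x)\}$. The Whitney covering argument provides disks $D_j$ with centers $p_j$ and radii $r(p_j)$, each meeting at most $C$ others. It also provides functions $\chi_j\in C_c^\infty(D_j)$ with
\[
\sum_j\chi_j^2=1\:,\qquad|\nabla^l\chi_j|\le C\,r(p_j)^{-l}\quad(l=1,2)\:.
\]
Let $\vartheta$ be the sum of the $\chi_j^2$ over the disks which meet $\{\inj\le2R+2\}$. Then $\vartheta=1$ on that set. We call $D_j$ {\it good} if it lies in $\{\inj>2R+3\}$. A good disk has radius $1/10$, and $\vartheta$ vanishes on it. A point with $\inj>R_1$ belongs to good disks only.

Fix $A=A(b)\ge1$ such that $|G_1-g_0|\le A/60$ on $X$. Let $\beta$ be a harmonic Beltrami differential with $\|\beta\|_\infty\le t$, as in (T2) in the Appendix. Writing $g_0=\varrho^2|dz|^2$, we set $g_\beta:=\varrho^2|dz+\beta\,d\bar z|^2$. Then $|g_\beta-g_0|\le3t$, and Cauchy's estimates give $\|g_\beta-g_0\|_{C^2}\le Ct$. We define
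\[
\tau:=1+60\,t+A\vartheta\:,\qquad h_\beta:=\tau\,g_\beta-\vartheta\,G_1-(1-\vartheta)\,g_0\:.
\]
Since $t\le1/60$,
\be\label{cone}
\big|h_\beta-(\tau-1)\,g_0\big|\;\le\;3t\tau+\frac{A\vartheta}{60}\;\le\;\frac{\tau-1}{10}\:.
\ee

\medskip
{\it Step 4: the correcting component.} On $D_j$ we use the coordinate $z$ of the Poincar\'e disk centered at $p_j$, and the three functions $\xi_{jl}=\mathrm{Re}\,(e^{-i\pi l/3}z)$ for $l=1,2,3$. Let $e_l$ be the Euclidean gradient of $\xi_{jl}$. Every symmetric tensor $h$ decomposes as
\[
h=\sum_lc_l\,d\xi_{jl}^2\:,\qquad c_l=\tfrac43\,h(e_l,e_l)-\tfrac13\,\mathrm{tr}\,h\:,
\]
where the trace is Euclidean. For $h=h_\beta$, the inequality (\ref{cone}) shows that $c_l/\big((\tau-1)\varrho^2\big)$ lies in $[0.4,\,0.9]$. Hence $h_\beta=\sum_la_{jl}^2\,d\xi_{jl}^2$ with smooth positive functions $a_{jl}$, which depend continuously on $\beta$ in $C^2$. The $C^2$-norm of $\chi_ja_{jl}$ is at most $C\sqrt t$ on good disks, and at most $C(b,t,\delta)$ on the others.

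We now introduce the twists
\[
\bp_2\::=\:\Big(\Lambda_j^{-1}\,\chi_j\,a_{jl}\;e^{i\Lambda_j\xi_{jl}}\Big)_{j,l}\:.
\]
They satisfy
\[
d\bp_2\cdot d\bp_2\;=\;h_\beta+\mathcal{E}\:,\qquad\mathcal{E}:=\sum_{j,l}\Lambda_j^{-2}\,\big(d(\chi_ja_{jl})\big)^2\:.
\]
We take for $\Lambda_j$ a large universal constant on good disks, and a large constant depending on $(b,t,\delta)$ on the others. In this way $|\mathcal{E}|\le t/100$, and
\be\label{hess}
|\nabla^2\bp_2|\le C\sqrt t\quad\text{on }\{\inj>R_1\}\:,\qquad|\nabla^2\bp_2|\le C(b,t,\delta)\quad\text{on }X\:.
\ee

\medskip
{\it Step 5: the conformal class.} The map $\bp_\beta:=(\bp_1,\bp_2)$ induces the metric
\[
G_\beta\;=\;\tau\,g_\beta+(1-\vartheta)(G_1-g_0)+\mathcal{E}\:.
\]
By (\ref{riem}), we can choose $\eta$ so small, in terms of $b$ and $t$, that $|G_\beta-\tau g_\beta|\le t/50$. Then $\bp_\beta$ is an immersion. Its Beltrami coefficient $\kappa_\beta$ depends continuously on $\beta$, and (\ref{belt}) shows that $\|\kappa_\beta-\beta\|_\infty\le t/6$.

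By (T2), the continuous map
\[
\beta\;\longmapsto\;\beta-\mathcal{B}(\kappa_\beta)\;=\;\mathcal{B}(\beta)-\mathcal{B}(\kappa_\beta)
\]
sends the finite-dimensional ball $\{\|\beta\|_\infty\le t\}$ into itself. At a fixed point we have $\mathcal{B}(\kappa_\beta)=0$. For this $\beta$, a reparametrization of $\bp_\beta$ is a smooth conformal immersion of $X$.

\medskip
{\it Step 6: the energy.} The vector $2\bH$ is the normal part of the $G_\beta$-trace of $\nabla^2\bp_\beta$. On $\{\inj>R_1\}$ we have $|G_\beta-g_0|\le Ct$. There, (\ref{riem}) and (\ref{hess}) give
\[
|\bH|^2d\mu\;\le\;\Big(\tfrac14|\Delta\bp_1|^2+C_b\,t\Big)\,d\mu_{g_0}\;\le\;\Big(\frac18+\frac\eps4+C_b\,(t+\eta)\Big)\,d\mu_{g_0}\:.
\]
If $t$ and $\eta$ are small enough, this is at most $(\frac18+\eps)\,d\mu_{g_0}$. On the rest of $X$ we have $\frac12g_0\le G_\beta\le C_b\,g_0$, and $|\nabla^2\bp_\beta|\le C(\eps,\delta)$. The asserted bound on the energy follows.

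\medskip
{\it Step 7: the dimension.} The disks of radius $\eta/2$ about the retained points $x_i$ are embedded and disjoint. Comparing areas, we see that the support of each component of $\bp_1$ meets at most $N(R,\eta)$ others. The support of each component of $\bp_2$ meets at most $C$ others.

We can therefore divide the real components of $\bp_\beta$ into $m$ classes, with $m$ depending only on $\eps$, so that the supports within each class are disjoint. We replace each class by the sum of its members. Near every point, the new map into $\R^m$ differs from $\bp_\beta$ by a linear isometry. It has the same induced metric and the same energy.
\qed

\subsection{Proof of Proposition~\ref{pr-eig}}

The inequality $\liminf\Lambda(\g)/\g\ge\pi$ follows from (R3). For the converse, take a metric of area one on $X$, with area measure $\omega$, and let $g_0$ be the conformal hyperbolic metric. All balls below are taken for $g_0$. By the Cauchy--Schwarz inequality and the conformal invariance of the Dirichlet integral, every Lipschitz function $u$ which vanishes outside a set $E$ satisfies
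\be\label{ray}
\lambda_1\,\big(1-\omega(E)\big)\int u^2\,d\omega\;\le\;\int|\nabla u|^2\:.
\ee
Given $\eps\in(0,1)$, we use (\ref{quarter}) to choose a radial function $b$, supported in a disk of radius $R$, with $\int b^2=1$ and $\int|\nabla b|^2\le\frac14+\eps$. Choose $N=N(R)$ such that, for $r\le R$, every hyperbolic disk of radius $2r$ is covered by $N$ disks of radius $r$. Put $\delta=\min\{\eps,1/(2N)\}$.

Suppose first that every ball of radius $R$ has $\omega$-measure at most $\delta$. As in \cite{BCG}, we set
\[
u_y(x):=\Big(\sum_{\tilde y}b\big(\mathrm{dist}(\tilde x,\tilde y)\big)^2\Big)^{1/2}\:,
\]
where $\tilde x$ is a lift of $x$ and the sum runs over all lifts of $y$. This function vanishes outside $B(y,R)$. Unfolding the sums gives $\int_X|\nabla u_y|^2\le\frac14+\eps$ for every $y$, and $\int_Xu_y(x)^2\,d\mu_{g_0}(y)=1$ for every $x$. Integrating (\ref{ray}) over $y$, we obtain
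\[
(1-\eps)\,\lambda_1\;\le\;\Big(\frac14+\eps\Big)\,4\pi(\g-1)\:.
\]

In the opposite case, we use a covering argument of the kind introduced by Korevaar \cite{Ko}. By continuity, there is $r\le R$ with $\max_x\omega(B(x,r))=\delta$. Let $x$ attain this maximum, so that $\omega(B(x,2r))\le N\delta\le\frac12$. Take a cut-off function equal to $1$ on $B(x,r)$, vanishing outside $B(x,2r)$, with gradient at most $1/r$. Its Dirichlet integral is at most $C(R)$, and (\ref{ray}) gives $\lambda_1\le2C(R)/\delta$. This bound does not depend on $\g$.

Letting $\g\to\infty$ and then $\eps\to0$ completes the proof.
\qed

\appendix
\section{Appendix}

\subsection{Notational Conventions}

We write $S^1=\R/2\pi\Z$, and cylinders carry the holomorphic coordinate $t+i\theta$. On a Riemann surface, $\Delta u$ and $|\nabla u|^2$ are identified with the measures $\Delta u\,dx_1dx_2$ and $|\nabla u|^2dx_1dx_2$, which do not depend on the coordinate. In pointwise estimates on a hyperbolic surface, derivatives and norms refer to $g_0$, and symmetric tensors are measured in operator norm.

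\subsection{An Estimate for Functions with Integrable Laplacian}

The truncation argument below goes back to Boccardo and Gallou\"et \cite{BG}. We include it because the constant must not depend on the ambient surface.

\begin{Lma}\label{L1}
Let $\Omega$ be a compact connected Riemannian surface with boundary, and let $K\ge1$. There is a constant $C(\Omega,K)$ such that, whenever $\Omega$ is embedded $K$-quasiconformally in a closed Riemann surface $X$, every $u\in W^{2,2}(X)$ satisfies
\[
\int_\Omega|\nabla u|\;\le\;C(\Omega,K)\int_X|\Delta u|\:.
\]
\end{Lma}
\pf We may assume that $\int_X|\Delta u|=1$, and that $0$ is a median of $u$ on $\Omega$. Let $u_s=\max\{-s,\min\{u,s\}\}$. Then $\int_X|\nabla u_s|^2=-\int_Xu_s\Delta u\le s$, and hence $\int_\Omega|\nabla u_s|^2\le Ks$.

Since $0$ is a median of $u_s$, the Sobolev--Poincar\'e inequality gives $\int_\Omega u_s^4\le Cs^2$. The set $\Omega\cap\{|u|\ge s\}$ therefore has area at most $Cs^{-2}$. We apply the Cauchy--Schwarz inequality on $\{|u|<1\}$ and on each set $\{2^j\le|u|<2^{j+1}\}$, and we find
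\[
\int_\Omega|\nabla u|\;\le\;C+C\sum_{j\ge0}2^{-j}\,2^{(j+1)/2}\;<\;\infty\:.
\]
\qed

\subsection{Beltrami Differentials}

A metric $E\,|dz|^2+2\,\mathrm{Re}\,(F\,dz^2)$ on $X$ is proportional to $|dz+\kappa\,d\bar z|^2$, where
\be\label{belt}
\kappa\;=\;\frac{2\,\overline{F}}{E+\sqrt{E^2-4|F|^2}}
\ee
is its Beltrami coefficient. We denote the corresponding Riemann surface by $X_\kappa$. Suppose that a smooth immersion has coefficient $\kappa$, and that $X_\kappa$ is biholomorphic to $X$. Composing with the biholomorphism then gives a smooth conformal immersion of $X$ with the same energy.

We use two standard facts from Teichm\"uller theory, for which we refer to \cite{IT} and \cite{AW}.
\begin{itemize}
\item[(T1)] Let $H^0(K_X^2)$ be the space of holomorphic quadratic differentials. In a suitable chart, the projection to Teichm\"uller space is a holomorphic map $\Pi$ from a neighborhood of $0$ in $L^\infty$ into $H^0(K_X^2)^*$, with $\Pi(0)=0$. Its differential at $0$ is $(P\kappa)(q)=\int_Xq\,\kappa$. If $\Pi(\kappa)=0$, then $X_\kappa$ is biholomorphic to $X$.
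\item[(T2)] Let $\g\ge2$ and $g_0=\varrho^2|dz|^2$. The harmonic Beltrami differentials are those of the form $\varrho^{-2}\,\overline q$ with $q\in H^0(K_X^2)$. The Bers embedding defines a holomorphic map $\mathcal{B}$ from the open unit ball of $L^\infty$ into the space of harmonic Beltrami differentials. It satisfies $\|\mathcal{B}(\kappa)\|_\infty\le3$ (Nehari), and $\mathcal{B}(\beta)=\beta$ for harmonic $\beta$ (Ahlfors--Weill). If $\mathcal{B}(\kappa)=0$, then $X_\kappa$ is biholomorphic to $X$.
\end{itemize}
By Cauchy's estimate, $\mathcal{B}$ is $6$-Lipschitz on the ball of radius $1/2$, for every $X$.

\end{document}
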